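# Double Scaling Limit and Topological Expansion for the ADE Cauchy Matrix Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every unitary minimal model coupled to two-dimensional gravity is expected to be the double scaling limit of a matrix integral. For each entry of the ADE list we take a *convergent* Cauchy multi-matrix integral with quadratic or cubic potentials, and prove that its eigenvalues and its free energy have such a limit. We then prove that the limit has a genus expansion to all orders, computed by the topological recursion. In type A the spectral curve is the Chebyshev curve of the minimal string.

**Contents.** 1. Introduction. 2. The ADE Cauchy matrix models. 3. The double scaling limit. 4. Loop equations and spectral curve. 5. Recursion relations and topological expansion. 6. Topological expansion of the free energy. A. Proof of the rigidity estimate. B. Differentials on the spectral curve. C. Derivation of $f_1$.

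## 1 Introduction

Much of the interest in the topological expansion of matrix integrals comes from two-dimensional gravity. If the potential approaches a critical one at the right speed as the matrices grow, all genera contribute at the same order. This double scaling limit was proposed in [1, 2, 3] as a definition of the sum over surfaces. It was extended in [4] to minimal models coupled to gravity, now called minimal strings.

The unitary minimal models are labelled by a simply laced Dynkin diagram, with Coxeter number $h$, and by $q=h\pm1$ [5]. Kostov [6, 7] predicted that all of them arise from models with one matrix on each node and a Cauchy interaction on each edge. The case $A_2$ is the Cauchy two-matrix model of [8]. Its topological expansion was computed by Bertola and Prats Ferrer [9], and general diagrams are treated in [10]. In these works the integral is formal, or the existence of the expansion is assumed.

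For convergent integrals the expansion is known away from critical points [11, 12]. Rigorous results at critical points rest on Riemann–Hilbert analysis in low rank. Pure gravity is treated in [13, 14], on complex contours, and critical edges of one-matrix models in [15, 16]. Duits, Hayford and Lee [17] recently reached the Ising point $(3,4)$ of the quartic two-matrix model. For Cauchy chains, Bertola and Bothner [18] analysed the non-critical hard edge with linear potentials and up to three matrices. We know of no rigorous construction of the other unitary minimal strings from convergent integrals.

In this work we treat the whole list, including types D and E. We prove three statements.

1. The double scaling limit exists for every real value of the coupling $t$, and the limiting eigenvalue process is universal (Theorem 3.1).
2. As $t\to+\infty$, all its resolvent correlators have an asymptotic expansion given by the topological recursion (Theorem 5.1).
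3. For a diagram with $r$ nodes, the limiting free energy satisfies (Theorem 6.1)

$$t\,\mathcal F'(t)\sim-2\pi^2q\,\lambda^2-\frac{r(q-1)}{24(h+q-1)}+\sum_{g\ge2}f_g\,\lambda^{2-2g},\qquad \lambda=\text{const}\cdot t^{\frac{h+q}{h+q-1}} .$$

The first term gives the string susceptibility exponent $-2/(h+q-1)$ of [19]. In type A the second term is the torus amplitude found from Liouville theory in [20], and the recursion is that of Eynard and Orantin [21] for the Chebyshev curve of [22]. By [23], that recursion computes the formal solution of the $(h,q)$ string equation.

The wall at the origin is what makes these theories stable, an idea that goes back to [24, 25]. We identify the limit through its genus expansion. We do not prove that $\mathcal F$ satisfies an exact differential equation.

In section 2 we define the models and their critical potentials.
In section 3 we construct the limit. The main tool is a rigidity estimate that remains uniform at critical points.
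In section 4 we find the spectral curve and the master loop equation of the limit.
In section 5 we solve that equation to all orders, with bounds on the remainders.
In section 6 we deduce the expansion of the free energy.
The appendices contain the proof of rigidity, the identities needed on the spectral curve, and the genus one computation.

## 2 The ADE Cauchy matrix models

Fix a connected simply laced Dynkin diagram with $r$ nodes, adjacency matrix $A$ and Coxeter number $h$. Fix $q\in\{h-1,h+1\}$ and put
$$b=1/h,\qquad \theta=q/h=1\pm b .$$
We have $A=2\cos(\pi\mathsf B)$, where $\mathsf B$ is symmetric and the eigenvalues of $h\mathsf B$ are the exponents of the diagram. These are integers in $[1,h-1]$. The Cartan matrix $\mathsf C=2-A$ is positive definite and its inverse has positive entries. Let $S$ be the positive unit vector with $AS=2\cos(\pi b)S$.

To each node $v$ attach a positive definite Hermitian matrix $H_v$ of size $N_v$ and a continuous potential $U_v:[0,\infty)\to\mathbb R$. The partition function is
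$$Z=\int_{H_v>0}\prod_v dH_v\;\frac{e^{-\sum_v\operatorname{tr}U_v(H_v)}}{\prod_{v\sim v'}\det(H_v\otimes1+1\otimes H_{v'})},\tag{2.1}$$
where each edge $v\sim v'$ is counted once. The eigenvalues $0<x_{v,1}<x_{v,2}<\cdots$ have density proportional to
$$\mathcal C(x)\prod_{v,i}e^{-U_v(x_{v,i})},\qquad \mathcal C(x)=\frac{\prod_v\prod_{i<j}(x_{v,i}-x_{v,j})^2}{\prod_{v\sim v'}\prod_{i,j}(x_{v,i}+x_{v',j})}.$$

The weight $\mathcal C$ is locally integrable. To see this, order all the points and bound each factor by the corresponding power of its larger argument. If the lowest points include $n_v$ of type $v$, their total degree, including Lebesgue measure, is $\frac12\mathbf n\cdot\mathsf C\mathbf n>0$. We assume that the potentials grow fast enough for $Z$ to be finite.

Write $\mathfrak m_v=\sum_i\delta_{x_{v,i}}$. The effective potential of a vector of densities $\sigma$ is
$$\Phi_v[\sigma](x)=U_v(x)-2\int\log|x-y|\,\sigma_v(y)\,dy+\sum_{v'}A_{vv'}\int\log(x+y)\,\sigma_{v'}(y)\,dy .$$
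Conditions on $\Phi_v$ are understood up to adding a constant to $U_v$.

### 2.1 Critical sequences

We measure eigenvalues in microscopic units. The limiting density will be
$$\sigma^t_v(x)=S_v\,(x^\theta-t\,x^{b-1}),\qquad t\in\mathbb R .\tag{2.2}$$

**Definition 2.1.** A sequence of models indexed by $N$ is *critical with coupling $t$* if there are a constant $M$, sets $\Sigma_v^N\subset[0,\infty)$, and real densities $\sigma_v^N$ vanishing off $\Sigma^N_v$, such that:

* **(C1)** $\Sigma_v^N$ is a finite union of compact intervals of length at least $1$, and contains any given $[0,L]$ for large $N$;
* **(C2)** $|\int\sigma^N_v-N_v|\le M$, $\;|\sigma^N_v(x)|\le M(x^{b-1}+x^M)$, and $\sigma_v^N\ge0$ on $[M,\infty)$;
* **(C3)** $\Phi_v[\sigma^N]\ge0$, with equality on $\Sigma^N_v$;
* **(C4)** $\sigma^N_v\to\sigma^t_v$ pointwise on $(0,\infty)$.

For $t\le0$ one may think of $\sigma^N$ as the rescaled equilibrium measure. For $t>0$ it is a signed solution whose left endpoint is held at $0$. Nothing is assumed about the number of cuts or about other critical points.

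### 2.2 Polynomial critical potentials

The following densities are familiar from the $O(n)$ model [26]. For $\alpha\in\{b-1,\theta\}$ let $j=\lceil\alpha\rceil$ and $\kappa=j-\alpha$, and set
$$\varrho_\alpha(x)=2^{1-\kappa}x^j\sinh\big(\kappa\operatorname{arcosh}\tfrac1x\big),\qquad 0<x<1 .$$
Then $\varrho_\alpha\sim x^\alpha$ at $0$, and $\varrho_\alpha$ vanishes like a square root at $1$.

The function $H(z)=z^j\cosh(\kappa\operatorname{arcosh}(-1/z))$ is holomorphic off $[0,1]$, with jump proportional to $\varrho_\alpha$. The Stieltjes transform of $\varrho_\alpha$ is therefore a multiple of $H$ plus a polynomial. On $(0,1)$,
$$H(x+i0)+H(x-i0)+2\cos(\pi b)H(-x)=0 .$$
Hence there is a polynomial $V_\alpha$ such that
$$\phi_\alpha(x)=V_\alpha(x)-\int_0^1\big(2\log|x-y|-2\cos(\pi b)\log(x+y)\big)\varrho_\alpha(y)\,dy$$
vanishes on $[0,1]$. For $x>1$, $\phi_\alpha'$ is the continuation of $2\pi i\varrho_\alpha$ through the upper half-plane:
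$$\phi_\alpha'(x)=2^{2-\kappa}\pi\,x^j\sin\big(\kappa\arccos\tfrac1x\big)>0 .\tag{2.3}$$
So $V_{b-1}$ is linear, while $V_\theta$ is quadratic for $q=h-1$ and cubic for $q=h+1$. The leading coefficients are positive.

Choose $c_0$ so that $\nu=c_0\varrho_\theta-\varrho_{b-1}$ has integral zero. The **standard family** is
$$U_v(x)=NS_v\big(V_\theta+s(c_0V_\theta-V_{b-1})\big)(\epsilon x),\qquad N_v=\Big\lfloor NS_v\int\varrho_\theta\Big\rfloor,$$
$$\epsilon=N^{-\frac h{h+q}},\qquad s=t\,N^{-\frac{h+q-1}{h+q}} .\tag{2.4}$$
We denote its partition function by $Z_N(t)$.

This family is critical, with $\sigma^N_v(x)=S_v\epsilon^{-\theta}(\varrho_\theta+s\nu)(\epsilon x)$ and $\Sigma_v^N=[0,1/\epsilon]$. Condition (C3) holds for large $N$ because $\phi'_{b-1}\le C\phi'_\theta$. Also $\varrho_{b-1}\le Cx^{b-1-\theta}\varrho_\theta$, so for large $N$
$$|s\nu(\epsilon x)|\le\tfrac12\varrho_\theta(\epsilon x)\quad\text{when } x\ge x_0:=C(1+|t|).\tag{2.5}$$
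The other conditions follow, uniformly for bounded $t$.

For $A_2$ and $q=4$ this is the Cauchy two-matrix model with two equal cubic potentials, tuned to the Ising point.

## 3 The double scaling limit

**Theorem 3.1.** *For every $t\in\mathbb R$ there is a law $\mathbb P_t$ on infinite configurations $(x_{v,i})_{i\ge1}$ such that the following hold.*

*(i) For every critical sequence with coupling $t$, the eigenvalues converge to $\mathbb P_t$ in finite-dimensional distributions. For $z\notin[0,\infty)$, the centred resolvents $\int(z-x)^{-1}(\mathfrak m_v-\sigma_v^N)(dx)$ converge with all their joint moments.*

*(ii) For the standard family there are quadratic polynomials $p_N$ such that $\log Z_N(t)-p_N(t)$ converges in $C^1_{\rm loc}(\mathbb R)$ to a function $\mathcal F(t)$.*

The polynomials $p_N$ are specified in Lemma 3.5.

### 3.1 Rigidity

For $T\ge3$ write $\langle z\rangle=T+|z|$ and $\ell(z)=\log\langle z\rangle$.

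**Proposition 3.2.** *For every $M\ge1$ there are constants $m_0$ and $C$, depending only on $M$ and the diagram, with the following property. Let $\mu_v\ge0$ be a density vanishing off a set $\Sigma_v\subset[0,\infty)$ which is a finite union of compact intervals of length at least $1$. Assume that, for all $v$:*

* **(R1)** $|\int\mu_v-N_v|\le M$ *and* $\mu_v(x)\le\langle x\rangle^M$;
* **(R2)** $\Phi_v[\mu]\ge-M\ell$ *on* $[0,\infty)$ *and* $\Phi_v[\mu]\le M\ell$ *on* $\Sigma_v$;
* **(R3)** $\int_0^T\mu_v\ge m_0$.

*Then there is a random variable $\Theta\ge0$ with $\mathbb Ee^\Theta\le C$ such that, for all $v$, $x$ and $i$,*
$$\Big|\mathfrak m_v([0,x])-\int_0^x\mu_v\Big|\le C\,(\Theta+\ell(x))\,\ell(x),\tag{3.1}$$
$$\Phi_v[\mu](x_{v,i})\le C\big(\Theta+\ell(x_{v,i})+\log^+(1/x_{v,i})\big).\tag{3.2}$$

The sizes $N_v$ do not appear in these bounds. The proof is in appendix A.

For a critical sequence let $\delta_v=\mathfrak m_v-\sigma^N_v$ and
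$$\Theta_*=1+\sup_{v,x}\frac{|\delta_v([0,x])|}{\log^2(3+x)} .$$
We may assume $M\ge1$ in Definition 2.1. Take $\mu_v=\sigma^N_v\mathbf 1_{[M,\infty)}$, which changes the effective potential by $O(\ell)$. Then Proposition 3.2 applies for large $N$, with a larger $M$ and a fixed large $T$. Thus **every moment of $\Theta_*$ is bounded uniformly in $N$.** In particular the laws of the eigenvalues are tight.

### 3.2 Gibbs states

For an infinite configuration we define $\delta_v=\mathfrak m_v-\sigma_v^t$ and $\Theta_*$ in the same way. Integrals against $\delta_v$ are limits of integrals over $[0,L]$, and are estimated by integrating by parts.

Call a law a *Gibbs state with coupling $t$* if $\Theta_*<\infty$ almost surely and the following holds for every $K$. Given the points with labels $i>K$, the remaining points have density proportional to
$$\mathcal C(x)\prod_{v}\prod_{i\le K}\Psi_v(x_{v,i})\quad\text{on}\quad 0<x_{v,1}<\dots<x_{v,K}<x_{v,K+1}.\tag{3.3}$$
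Here $\mathcal C$ involves only the labels $i\le K$, and with $\delta^K_v=\sum_{i>K}\delta_{x_{v,i}}-\sigma_v^t$,
$$\log\Psi_v(x)=2\int\log\Big|1-\frac xy\Big|\,\delta^K_v(dy)-\sum_{v'}A_{vv'}\int\log\Big(1+\frac xy\Big)\,\delta^K_{v'}(dy).\tag{3.4}$$
Equations of this kind were used for log-gases in [27].

**Lemma 3.3.** *Every limit point of a critical sequence with coupling $t$ is a Gibbs state with coupling $t$.*

*Proof.* By (C3), formulas (3.3) and (3.4) hold at finite $N$, with $\sigma^N$ in place of $\sigma^t$, whenever $[0,x_{v,K+1}]\subset\Sigma^N_v$ for all $v$. By Skorokhod's theorem we may assume that the points and $\Theta_*$ converge almost surely along a subsequence.

For bounded $x$, the part $y>L$ of (3.4) is $O(\Theta_*L^{-1}\log^2L)$, uniformly in $N$. On $[0,L]$ the densities converge in $L^p$ for some $p>1$, by (C2) and (C4). So the weights $\Psi_v$ converge boundedly. Since $\mathcal C$ is locally integrable, the conditional laws converge on the event that all the limiting $x_{v,K+1}$ are positive.

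The probability of this event tends to $1$ as $K\to\infty$. Hence the limiting points are almost surely positive and distinct, and (3.3) holds for every $K$. ∎

**Lemma 3.4.** *Let $\mathbb P$ and $\widetilde{\mathbb P}$ be Gibbs states with couplings $t<\tilde t$. Then $\mathbb E\,\mathcal O\le\widetilde{\mathbb E}\,\mathcal O$ for every bounded increasing function $\mathcal O$ of finitely many points.*

*Proof.* Take independent samples $x$ and $\tilde x$. Their counting functions at $y$ differ by $(\tilde t-t)hS_vy^b+O(\log^2y)$. So with probability tending to $1$ as $K\to\infty$, we have $x_{v,i}\le\tilde x_{v,i}$ for all $v$ and all $i>K$.

The coupling drops out of (3.4), because
$$2\int_0^\infty\log\Big|1-\frac xy\Big|y^{b-1}dy=\frac{2\pi x^b}{b\tan\pi b}=2\cos(\pi b)\int_0^\infty\log\Big(1+\frac xy\Big)y^{b-1}dy .$$
Therefore
$$\frac{\widetilde\Psi_v(x)}{\Psi_v(x)}=\prod_{i>K}\Big(\frac{1-x/\tilde x_{v,i}}{1-x/x_{v,i}}\Big)^2\prod_{v'\sim v}\prod_{i>K}\frac{1+x/x_{v',i}}{1+x/\tilde x_{v',i}},$$
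and on the above event every factor is increasing on $(0,x_{v,K+1})$.

The kernels $(y-x)_+^2$ and $(x+y)^{-1}$ are totally positive of order two. Hence the two conditional densities $f,\tilde f$ satisfy
$$\tilde f(x\vee y)\,f(x\wedge y)\ge\tilde f(x)\,f(y)\quad\text{for all }x,y .$$
The Holley–Preston theorem [28, Theorem 2.2] states that this inequality implies $\int\mathcal Of\le\int\mathcal O\tilde f$ for increasing $\mathcal O$. Now let $K\to\infty$. ∎

### 3.3 Variation with respect to $t$

We need two operators. For a function $\xi$ and a vector of functions $\eta$, set
$$Q_\xi(\delta)=\sum_v\iint\frac{\xi(x)-\xi(y)}{x-y}\,d\delta_v\,d\delta_v-\sum_{v\sim v'}\iint\frac{\xi(x)+\xi(y)}{x+y}\,d\delta_v\,d\delta_{v'},$$
$$\mathcal H_v[\eta](x)=2\,\mathrm{pv}\!\int_0^\infty\frac{\eta_v(y)}{x-y}dy+\sum_{v'}A_{vv'}\int_0^\infty\frac{\eta_{v'}(y)}{x+y}dy .$$

If $\xi$ is linear near $0$ with $\xi(0)=0$, and $|\xi^{(j)}|\le(1+x)^{1/2-j}$ for $j\le3$, then
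$$|Q_\xi(\delta)|\le C\Theta_*^2 .\tag{3.5}$$
Indeed, the second kernel is the first one evaluated at $(x,-y)$ for the odd extension of $\xi$. The mixed derivative $\partial_x\partial_y$ of either kernel is $O\big((1+x)^{-1}(1+y)^{-1}(1+x+y)^{-1/2}\big)$, and we integrate by parts twice.

Similarly, if $|\eta_v^{(j)}|\le x^{b-j}(1+x)^{-2}$ for $j\le2$, then $\mathcal H_v[\eta]'=O(\min(x^{b-1},x^{-2}))$. So
$$\Big|\int\mathcal H_v[\eta]\,d\delta_v\Big|\le C\Theta_* .\tag{3.6}$$

Now consider the standard family with bounded $t$, and write a dot for $\partial_t$. As in the transport method of [29], we compensate the change of potential by a vector field. Let $\eta_v(x)=\int_0^x\dot\sigma^N_v$, which vanishes for $x\ge1/\epsilon$. Fix a smooth function $\chi$ that equals $0$ on $[0,x_0]$ and $1$ for large $x$. For large $N$ define
$$\xi=\chi\,\eta_v/\sigma_v^N\ \text{ on }(0,1/\epsilon),\qquad \xi=\dot\Phi_v/\Phi_v'\ \text{ on }(1/\epsilon,\infty),$$
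where $\Phi_v=\Phi_v[\sigma^N]$. This does not depend on $v$. By (2.3), the two expressions form one analytic function near $1/\epsilon$. Put
$$\mathcal A_\chi=Q_\xi(\delta)+\sum_v\int\mathcal H_v[(1-\chi)\eta]\,d\delta_v .\tag{3.7}$$

**Lemma 3.5.** *We have $|\mathcal A_\chi|\le C\Theta_*^2$ uniformly in $N$. Let $p_N$ be the quadratic polynomial with $p_N(0)=\log Z_N(0)$ and $p_N'(t)=-\sum_v\int\dot U_v\sigma^N_v$. Then, for bounded Lipschitz $\mathcal O$,*
$$\partial_t(\log Z_N-p_N)=-\mathbb E\mathcal A_\chi,\qquad \partial_t\mathbb E\,\mathcal O=-\mathbb E\sum_{v,i}\xi(x_{v,i})\,\partial_{v,i}\mathcal O-\operatorname{Cov}(\mathcal O,\mathcal A_\chi).\tag{3.8}$$

*Proof.* We can write $\xi(x)=\chi(x)\,\epsilon^{\theta-b}\,\Xi(\epsilon x)$. By (2.5), $|\Xi^{(j)}(X)|\le CX^{b-\theta-j}$ for $\epsilon x_0\le X\le2$. By (2.3), there is a bounded number $c_1$ such that $\Xi(X)-c_1X$ has $j$-th derivative $O(X^{-j})$ for $X\ge2$. Since $\theta\ge b$, it follows that
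$$\xi=c_Nx+\tilde\xi,\qquad c_N\to0,\qquad |\tilde\xi^{(j)}|\le C(1+x)^{-j}.$$
The linear part has constant kernels, and the total masses of the $\delta_v$ are bounded. So it contributes $O(c_N)$ to $Q_\xi$. The bound on $\mathcal A_\chi$ now follows from (3.5) and (3.6).

Integration by parts in the eigenvalue integral gives
$$\mathbb E\Big[\mathcal O\Lambda+\sum_{v,i}\xi(x_{v,i})\partial_{v,i}\mathcal O\Big]=0,\qquad\Lambda=Q_\xi(\mathfrak m)-\sum_v\int\xi U_v'\,d\mathfrak m_v .$$
Substituting $\mathfrak m=\sigma^N+\delta$ and using the definition of $\Phi_v$, we obtain
$$\Lambda=Q_\xi(\delta)-\sum_v\int\mathcal H_v[\xi\sigma^N]\,d\delta_v-\sum_v\int\xi\Phi_v'\,d\mathfrak m_v .$$
Here $\xi\sigma^N=\chi\eta$, and $\xi\Phi'_v=\dot\Phi_v$ vanishes on $\Sigma^N_v$. Differentiating the definition of $\Phi_v$ in $t$ and integrating by parts gives $\mathcal H_v[\eta]=\dot U_v-\dot\Phi_v$. Therefore
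$$-\sum_v\int\dot U_v\,d\mathfrak m_v=\Lambda-\mathcal A_\chi+p_N'(t).$$
The left side is the $t$-derivative of the logarithm of the integrand of $Z_N$, so (3.8) follows. ∎

### 3.4 Proof of Theorem 3.1

Let $\mathcal O$ be a finite product of functions of single points, each smooth, nonnegative, nondecreasing and eventually constant. Such observables determine the law. By Lemma 3.5, $t\mapsto\mathbb E\,\mathcal O$ is locally Lipschitz in the standard family, uniformly in $N$.

Take limit points of that family at $t-\varepsilon$ and $t+\varepsilon$ along one subsequence. They are Gibbs states whose expectations of $\mathcal O$ differ by $O(\varepsilon)$. By Lemma 3.4, the expectation in any Gibbs state with coupling $t$ lies between these two numbers. So there is exactly one Gibbs state $\mathbb P_t$ with coupling $t$.

Tightness and Lemma 3.3 give convergence in law. The moments of the centred resolvents converge because $\Theta_*$ has uniformly bounded moments. This proves (i).

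If $t_N\to t$, the standard models at $t_N$ form a critical sequence with coupling $t$. The bounds used for (3.5) and (3.6) allow dominated convergence in (3.7). Hence $\partial_t(\log Z_N-p_N)$ converges locally uniformly to
$$\mathcal F'(t)=-\mathbb E_t\mathcal A_\chi,\qquad\text{where now}\quad\eta_v=-hS_vx^b,\quad\xi=\chi\eta_v/\sigma_v^t .\tag{3.9}$$
This proves (ii). It also shows that (3.9) does not depend on $\chi$. ∎

## 4 Loop equations and spectral curve

From now on we work under $\mathbb P_t$ with $t$ large. Constants do not depend on $t$.

### 4.1 Definitions

The resolvents of the limiting process are
$$W_v(z)=G^t_v(z)+\int\frac{\delta_v(dx)}{z-x},\qquad G_v^t(z)=\pi S_v\Big(\frac{(-z)^\theta}{\sin\pi\theta}+t\,\frac{(-z)^{b-1}}{\sin\pi b}\Big).$$
The jumps of the two terms cancel. So $W_v$ is meromorphic on $\mathbb C$, with a pole of residue $1$ at each $x_{v,i}$. Put
$$Y_v(z)=2W_v(z)+\sum_{v'}A_{vv'}W_{v'}(-z).$$
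For $x>0$ we have $G^t(x+i0)+G^t(x-i0)+AG^t(-x)=0$. Therefore $\Psi_v'/\Psi_v$ is $Y_v$ with the poles of labels $i\le K$ removed.

We shall use a standard consequence of the subharmonicity of $\log|f|$.

**(S)** Suppose $f$ is holomorphic in a disc of radius $R$ with real centre, and $|f(z)|\le(R/|\operatorname{Im}z|)^m$. Then $|f|\le C_m$ in the concentric disc of radius $R/2$.

Let $\xi$ be smooth, with $\xi(0)=0$ and support in $[0,L/2]$. Let $Y^L_v$ be $Y_v$ with its poles in $|z|\le L$ removed. With sums running over the points in $[0,L]$, define
$$\Lambda_{v,\xi}=\sum_{i,j}\frac{\xi(x_{v,i})-\xi(x_{v,j})}{x_{v,i}-x_{v,j}}-\sum_{v'\sim v}\sum_{i,j}\frac{\xi(x_{v,i})}{x_{v,i}+x_{v',j}}+\sum_i\xi(x_{v,i})Y_v^L(x_{v,i}).$$
By (S), $|Y^L_v|\le C_L\,t\,\Theta_*$ on $[0,L/2]$. Hence $|\Lambda_{v,\xi}|\le C_L\|\xi\|_{C^1}(t\Theta_*)^2$.

Integrate by parts in (3.3) on the event that all $x_{v',K+1}>L$, and let $K\to\infty$. This gives the loop equation
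$$\mathbb E_t\Big[\mathcal O\,\Lambda_{v,\xi}+\sum_i\xi(x_{v,i})\,\partial_{v,i}\mathcal O\Big]=0 .\tag{4.1}$$
It holds whenever $\mathcal O$ and its first derivatives are bounded by a polynomial in $\Theta_*$.

### 4.2 The spectral curve

Define $a>0$ and the expansion parameter $\lambda$ by
$$t=\max(\theta,1)\,a^{1+\theta-b},\qquad\lambda=a^{1+\theta}.\tag{4.2}$$
The spectral curve is
$$z=-2a\cosh\tau,\qquad G_v(z)=\frac{2\pi S_v\,a^\theta}{\sin\pi\theta}\cosh\theta\tau .\tag{4.3}$$
The strip $|\operatorname{Im}\tau|<\pi$ covers $\mathbb C\setminus[2a,\infty)$. Near the cut we use $\zeta=\tau-i\pi$, so that $z=2a\cosh\zeta$. The density on the cut is $\rho_v=2S_va^\theta\sinh\theta\zeta$.

Expanding at infinity and using (4.2), we find for both values of $q$
$$G_v(z)-G^t_v(z)=-\frac{\theta\lambda^2}{t}\,\frac{\pi S_v}{\sin\pi b}\,(-z)^{-1-b}\big(1+O(a/|z|)\big).\tag{4.4}$$
Thus $G-G^t$ is the Stieltjes transform of $\rho-\sigma^t$. This density has mass zero and is $O(x^{-1-b})$ at infinity for fixed $t$. In particular $W_v-G_v$ is the Stieltjes transform of $\mathfrak m_v-\rho_v$.

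The leading part of $Y_v$ is $Y_v^{(0)}=2G_v(z)+(AG)_v(-z)$. It satisfies
$$Y_v^{(0)}dz=\lambda\,y_v(\zeta)\,d\zeta,\qquad y_v(\zeta)=8\pi i\,S_v\sinh\theta\zeta\,\sinh\zeta .\tag{4.5}$$
The corresponding effective potential $\Phi^\circ_v$ vanishes on the cut. In the gap it is
$$\Phi^\circ_v(2a\cos\varphi)=8\pi\lambda S_v\int_0^\varphi\sin\theta s\,\sin s\,ds,\qquad0\le\varphi\le\pi/2 .\tag{4.6}$$
Since $\theta\le3/2$, it increases all the way to the wall at the origin.

**Lemma 4.1.** *There is $\Theta\ge0$ with $\mathbb E_te^\Theta\le C$ such that*
$$|(\mathfrak m_v-\rho_v)([0,x])|\le C\big(\Theta+\log(t+x)\big)^2\quad\text{for all }v,x .\tag{4.7}$$
*For fixed $\varphi\in(0,\pi/2)$, the probability that $[0,2a\cos\varphi]$ contains a point is $O(\lambda^{-\infty})$.*

*Proof.* In the standard family take $\mu=\rho\mathbf 1_{[0,L]}+\sigma^N\mathbf 1_{(L,\infty)}$. Then
$$\mu-\sigma^N=(\rho-\sigma^t)-(\rho-\sigma^t)\mathbf 1_{(L,\infty)}+(\sigma^t-\sigma^N)\mathbf 1_{[0,L]} .$$
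Choose first $L$ and then $N$ large. The last two terms then have total variation at most $1$, and their integrals against $\log|1\mp x/y|$ are at most $\log(3+x)$ in absolute value. So $\Phi[\mu]=\Phi[\sigma^N]+\Phi^\circ+O(\ell)$.

Proposition 3.2 therefore applies with $T=Ct$, $\Sigma_v=[2a,1/\epsilon]$, and $M$ independent of $t$. Letting $N\to\infty$ gives (4.7). It follows that the moments of $\Theta_*$ grow at most polynomially in $t$. By (3.2) and (4.6), there is also $c>0$ such that, outside an event of probability $O(e^{-c\lambda})$, no point lies in $[e^{-c\lambda},2a\cos\varphi]$.

It remains to exclude points below $e^{-c\lambda}$. Take $\xi$ supported in $[0,2]$, with $\xi(x)=x$ on $[0,1]$. Let $n_v=\mathfrak m_v([0,1])$. Outside the exceptional event,
$$\sum_v\Lambda_{v,\xi}=\tfrac12\,\mathbf n\cdot\mathsf C\mathbf n+O\big(e^{-c\lambda}t^2\Theta_*^2\big).$$
The left side has mean zero by (4.1). Since $\frac12\mathbf n\cdot\mathsf C\mathbf n\ge1$ for $\mathbf n\neq0$, we conclude that $\mathbb P_t(\mathbf n\ne0)=O(\lambda^{-\infty})$. ∎

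### 4.3 The master loop equation

Introduce the random odd functions
$$w_v(\tau)=\big(W_v(z)-G_v(z)\big)\frac{dz}{d\tau}.$$
For any vector function $w$ put
$$\widehat w(\zeta)=2w(i\pi+\zeta)-Aw(\zeta).$$
Then $Y_v\,dz=(\lambda y_v+\widehat w_v)\,d\zeta$. For $z=2a\cosh\zeta$ and $z_j=-2a\cosh\tau_j$, write
$$\frac{dz\,dz_j}{(z-z_j)^2}=D(\zeta,\tau_j)\,d\zeta\,d\tau_j,\qquad D(\zeta,\tau)=-\frac{\sinh\zeta\,\sinh\tau}{(\cosh\zeta+\cosh\tau)^2}.$$
The recursion kernel is built from the matrices
$$\mathsf E(\tau)=\frac{i\,\sinh((1-\mathsf B)\tau)}{\sin(\pi\mathsf B)\,\sinh\tau},\qquad k(\tau,\zeta)=\tfrac12\big(\mathsf E(\tau-\zeta)-\mathsf E(\tau+\zeta)\big).\tag{4.8}$$

Fix a small $\varphi_0>0$, and let $\mathcal S$ be the strip $|\operatorname{Im}\tau|<\pi-\varphi_0$. For $\varphi\in(\varphi_0,\pi/2)$ let $\Gamma$ be the line $\operatorname{Im}\zeta=-\varphi$, oriented to the right. In appendix B we show that every odd holomorphic function $w$ on $\mathcal S$, with polynomial growth on closed substrips, satisfies
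$$w(\tau)=\frac1{2\pi i}\int_\Gamma k(\tau,\zeta)\,\widehat w(\zeta)\,d\zeta,\qquad|\operatorname{Im}\tau|<\pi-\varphi .\tag{4.9}$$

Let $\mathcal X=\prod_{v,i}\chi_0(x_{v,i}/2a)$, where $\chi_0$ is a smooth step from $0$ on $[0,\cos\varphi_0]$ to $1$ on $[\cos(\varphi_0/2),\infty)$. Write $\mathbb E^*[\,\cdot\,]=\mathbb E_t[\mathcal X\,\cdot\,]/\mathbb E_t\mathcal X$. By Lemma 4.1, $\mathcal X=1$ outside an event of probability $O(\lambda^{-\infty})$. When $\mathcal X\neq0$, the function $w$ is holomorphic on $\mathcal S$. On closed substrips (4.7) gives
$$|w_v(\tau)|\le C(\Theta+\log\lambda+|\tau|)^2.\tag{4.10}$$

We say that a function of $\tau_1,\dots,\tau_n\in\mathcal S$ is $O^*(\varepsilon)$ if, on each closed substrip, it is bounded by $C\varepsilon(\log\lambda+\sum|\tau_j|)^C$.

**Proposition 4.2.** *Let $\mathcal P$ be a polynomial in $w_{v_1}(\tau_1),\dots,w_{v_n}(\tau_n)$, and let $\partial_j\mathcal P$ be its partial derivatives. Choose $\varphi$ so that $\tau$ and all $\tau_j$ satisfy $|\operatorname{Im}|<\pi-\varphi$. Then, up to $O^*(\lambda^{-\infty})$,*
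$$\mathbb E^*[w_{v_0}(\tau)\mathcal P]=-\sum_v\int_\Gamma\frac{d\zeta}{2\pi i}\,k_{v_0v}(\tau,\zeta)\;\mathbb E^*\Big[\frac{\widehat w_v^{\,2}\,\mathcal P}{2\lambda y_v}+\Big(1+\frac{\widehat w_v}{\lambda y_v}\Big)\sum_{j:\,v_j=v}D(\zeta,\tau_j)\,\partial_j\mathcal P\Big].\tag{4.11}$$

*Proof.* Let $\mathcal D=\{2a\cosh\zeta:|\operatorname{Im}\zeta|\le\varphi\}$. This region lies in $\operatorname{Re}z>0$ and contains none of the $z_j$. Consider
$$\mathcal Q_v(z)=\mathcal X\mathcal P\big(Y_v^2-(Y_v^{(0)})^2\big)+2\mathcal XY_v\sum_{j:\,v_j=v}\frac{dz_j}{d\tau_j}\frac{\partial_j\mathcal P}{(z-z_j)^2}+4\mathcal P\sum_i\frac{\partial_{v,i}\mathcal X}{z-x_{v,i}} .$$
The function $(Y_v^{(0)})^2$ is even in $\zeta$, hence holomorphic in $z$ near $\mathcal D$. So the only singularities of $\mathcal Q_v$ near $\mathcal D$ are the points $x_{v,i}$.

Take $\chi_1\in C_c^\infty(0,\infty)$ equal to $1$ on an interval $J$. Apply (4.1) with $\mathcal O=\mathcal X\mathcal P$ and $\xi(x)=\chi_1(x)/(z-x)$. Since $Y_v$ has residue $2$ at $x_{v,i}$, four times the expression inside (4.1) has the same principal parts on $J$ as $\mathcal Q_v$.

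Their difference is holomorphic across $J$, and off the real axis it has the same mean as $\mathcal Q_v$. By (S), it is locally bounded by a polynomial in $\Theta_*$. Hence $\mathbb E_t\mathcal Q_v$ extends holomorphically to a neighbourhood of $\mathcal D$. By (4.7) and (S), for fixed $t$ it is $O(|z|^{\theta-1}\log^4|z|)$ at infinity in $\mathcal D$.

The only zero of $y_v$ in $|\operatorname{Im}\zeta|\le\varphi$ is a double zero at $0$. Therefore
$$k_{v_0v}(\tau,\zeta)\,\frac{(dz/d\zeta)^2}{y_v(\zeta)}\;\mathbb E_t\mathcal Q_v$$
is holomorphic in this strip, odd in $\zeta$, and exponentially decaying. Its integral over $\Gamma$ equals its integral over $\mathbb R$, which is zero.

On $\Gamma$, the last term of $\mathcal Q_v$ contributes $O^*(\lambda^{-\infty})$, by Lemma 4.1. The other terms, multiplied by $(dz/d\zeta)^2$, are $\mathcal X$ times
$$(2\lambda y_v\widehat w_v+\widehat w_v^{\,2})\,\mathcal P+2(\lambda y_v+\widehat w_v)\sum_{j:\,v_j=v}D(\zeta,\tau_j)\,\partial_j\mathcal P .$$
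Divide the vanishing integral by $2\lambda$, sum over $v$, and use (4.9). ∎

## 5 Recursion relations and topological expansion

We define functions $w_{g,n}$ of $n$ pairs $(v_j,\tau_j)$. They do not depend on $t$. An argument $\hat\zeta_v$ means that the hat is applied in that slot and the component $v$ is taken.

Put $w_{0,1}=0$, since $G$ has been subtracted. For $m\in\mathbb Z$ define the matrices
$$\mathsf A_m=\frac{\sin\pi m\mathsf B}{\sin\pi\mathsf B},\qquad \mathsf X_m=-\sum_{\substack{0<j<|m|\\ j\not\equiv m\ (2)}}\mathsf A_j ,$$
which are bounded in $m$. The two-point function is
$$w_{0,2}(v,\tau;v',\tau')=\sum_{m\in\mathbb Z}(\mathsf X_m)_{vv'}\Big[\frac1{(\tau-\tau'-i\pi m)^2}-\frac1{(\tau+\tau'-i\pi m)^2}\Big].\tag{5.1}$$
Let $w^*_{g,n}=w_{g,n}$, with the single exception
$$w^*_{0,2}(\hat\zeta_v;v',\tau'):=w_{0,2}(\hat\zeta_v;v',\tau')+\delta_{vv'}D(\zeta,\tau')=2\,\partial_\zeta k_{v'v}(\tau',\zeta).\tag{5.2}$$
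The last equality is proved in appendix B.

For a list $I$ of $n$ pairs with $2g-1+n>0$, the topological recursion is
$$w_{g,n+1}(v_0,\tau;I)=-\frac14\sum_v\operatorname*{Res}_{\zeta=0}\frac{k_{v_0v}(\tau,\zeta)}{y_v(\zeta)}\,\mathcal R^v_{g,n}(\zeta;I),\tag{5.3}$$
$$\mathcal R^v_{g,n}=w_{g-1,n+2}(\hat\zeta_v;\hat\zeta_v;I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}w^*_{g_1,|I_1|+1}(\hat\zeta_v;I_1)\;w^*_{g_2,|I_2|+1}(\hat\zeta_v;I_2).$$
Terms of negative genus are zero. For $A_{h-1}$ this is the Eynard–Orantin recursion for the curve $x\propto T_h(u)$, $y\propto T_q(u)$; see appendix B.3.

**Theorem 5.1.** *Fix $n\ge1$, $g_0\ge0$ and $c>0$. As $t\to+\infty$, the joint cumulants under $\mathbb P_t$ satisfy*
$$\big\langle w_{v_1}(\tau_1)\cdots w_{v_n}(\tau_n)\big\rangle_c=\sum_{g=0}^{g_0}\lambda^{2-2g-n}\,w_{g,n}(v_1,\tau_1;\dots;v_n,\tau_n)+O\Big(\lambda^{-2g_0-n}\big(1+\textstyle\sum|\tau_j|\big)^C\Big).$$
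*The estimate is uniform for $|\operatorname{Im}\tau_j|<\pi$ with $\operatorname{dist}(z_j,[0,\infty))\ge c\,(a+|z_j|)$.*

*Proof.* Let $K_n$ be the cumulants of $w$ under $\mathbb E^*$. Apply (4.11) to the formal series $\mathcal P=\exp\sum_js_jw_{v_j}(\tau_j)$, divide by $\mathbb E^*\mathcal P$, and take the coefficient of $s_1\cdots s_n$.

The term without $\lambda^{-1}$ occurs only for $n=1$, where it equals $-\frac1{2\pi i}\int_\Gamma kD\,d\zeta$. This is $w_{0,2}$, by (4.9) and (5.2), because the odd holomorphic function $k(\tau,\zeta)\partial_\zeta k(\tau_1,\zeta)$ integrates to zero. Hence, up to $O^*(\lambda^{-\infty})$,
$$\begin{aligned}K_{n+1}(v_0,\tau;I)=\delta_{n,1}w_{0,2}-\frac1{4\pi i\lambda}\sum_v\int_\Gamma\frac{k_{v_0v}}{y_v}\Big[&K_{n+2}(\hat\zeta_v;\hat\zeta_v;I)+\sum_{I_1\sqcup I_2=I}K_{|I_1|+1}(\hat\zeta_v;I_1)K_{|I_2|+1}(\hat\zeta_v;I_2)\\&+2\sum_{j:\,v_j=v}D(\zeta,\tau_j)\,K_n(\hat\zeta_v;I\setminus j)\Big]d\zeta .\end{aligned}\tag{5.4}$$

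We first show that the formal series $K^\circ_n=\sum_g\lambda^{2-2g-n}w_{g,n}$ solve (5.4) exactly. By induction from (5.2) and (5.3), each $w_{g,n}$ with $2g-2+n>0$ is a finite sum of tensor products of columns of odd derivatives $\mathsf E^{(j)}(\tau_i)$. In particular it is bounded on closed substrips.

By (B.2), the hats of these columns are even in $\zeta$, with poles only on $i\pi\mathbb Z$. Together with (5.2) and (B.3), this shows that $\mathcal R^v_{g,n}$ is even and meromorphic on $|\operatorname{Im}\zeta|\le\varphi$. Its only pole there is $0$, and it is bounded at infinity. The function $k\mathcal R/y$ is therefore odd, and its integral over $\Gamma$ is $\pi i$ times its residue at $0$.

Order by order, the bracket in (5.4) differs from $\mathcal R^v_{g,n}$ only by a multiple of $D(\zeta,\tau_1)D(\zeta,\tau_2)$ when $(g,n)=(0,2)$. That term has a double zero and gives no residue. So for the series $K^\circ_n$, equation (5.4) is exactly (5.3).

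Now we bound the remainders. By (4.10), $K_n=O^*(1)$ for every $n$. Suppose that, for every $n$, $K_n$ agrees with $K_n^\circ$ up to $O^*(\lambda^{-j})$.

Given a closed substrip, choose $\varphi$ close enough to $\varphi_0$. The points $\zeta$ and $i\pi+\zeta$ with $\zeta\in\Gamma$ then lie in another closed substrip. On $\Gamma$ the functions $1/y_v$ and $D$ are bounded, and
$$|k(\tau,\zeta)|\le C\big(e^{-b|\tau-\zeta|}+e^{-b|\tau+\zeta|}\big).$$
So (5.4) improves the agreement to $O^*(\lambda^{-j-1})$. By induction the expansion holds to all orders. Expanding one order further removes the factors of $\log\lambda$.

Finally, at the points allowed in the theorem, (4.10) holds without the cutoff $\mathcal X$. Replacing $\mathbb E^*$ by $\mathbb E_t$ therefore costs only $O^*(\lambda^{-\infty})$. ∎

## 6 Topological expansion of the free energy

**Theorem 6.1.** *As $t\to+\infty$, for every $g_0$,*
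$$t\,\mathcal F'(t)=\sum_{g=0}^{g_0}f_g\,\lambda^{2-2g}+O(\lambda^{-2g_0}).$$
*Here $f_0=-2\pi^2q$, and for $g\ge1$*
$$f_g=\frac{\max(h,q)}{16}\sum_v\operatorname*{Res}_{\zeta=0}\frac{\sinh b\zeta}{\sinh\theta\zeta\,\sinh\zeta}\,\mathcal R^v_{g,0}(\zeta).\tag{6.1}$$
*In particular $f_1=-\dfrac{r(q-1)}{24(h+q-1)}$.*

*Proof.* We choose the cutoff in (3.9) so that only resolvents appear. Let $\chi_2$ be a smooth step from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. For $R\ge2x_0$ take
$$\chi(x)=\chi_2(x/x_0)\,\frac{x^2}{x^2+R^2}.$$
Formula (3.9) holds for the cutoffs $1-(1-\chi)(1-\chi_2(x/L))$. By dominated convergence as $L\to\infty$, it also holds for $\chi$.

For this choice $|\xi^{(j)}|\le CR^{-1/2}(1+x)^{1/2-j}$, so $Q_\xi(\delta)=O(R^{-1/2}\Theta_*^2)$ by (3.5). By (3.6), replacing $1-\chi$ with $R^2/(x^2+R^2)$ costs $O(t^4R^{-2}\Theta_*)$.

Put $g(z)=\pi(-z)^b/\sin\pi b$. The Stieltjes transform of $R^2x^b/(x^2+R^2)$ is $R^2g(z)/(z^2+R^2)$ minus its principal parts at $\pm iR$. The term containing $g(z)$ drops out of $\mathcal H$, because $AS=2\cos(\pi b)S$. The principal parts give
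$$\mathcal H_v\Big[\frac{R^2\,\eta}{x^2+R^2}\Big](x)=2\pi h\,S_v\,R^{1+b}\operatorname{Re}\frac{e^{i\pi b/2}}{iR-x}.$$
Consequently
$$\mathcal F'(t)=-2\pi h\,R^{1+b}\operatorname{Re}\Big[e^{i\pi b/2}\sum_vS_v\,\mathbb E_t(W_v-G^t_v)(iR)\Big]+O(t^CR^{-1/2}).\tag{6.2}$$

A term $\kappa\,\frac{\pi}{\sin\pi b}(-z)^{-1-b}$ in $S\cdot\mathbb E_t(W-G^t)$ contributes $2\pi^2h\kappa$ to (6.2). By (4.4), the planar part has $\kappa=-\theta\lambda^2/t$. This gives $f_0$.

For the higher genera, let $\operatorname{Re}\tau\to+\infty$. Up to relative errors $O(a/|z|)$, we have
$$S^{\mathsf T}k(\tau,\zeta)\sim\frac{i\,e^{-b\tau}\sinh b\zeta}{\sin\pi b}\,S^{\mathsf T},\qquad (-z)^{-1-b}\frac{dz}{d\tau}\sim-a^{-b}e^{-b\tau}.$$
By (5.3) and (4.5), the term $\lambda^{1-2g}w_{g,1}$ therefore has
$$\kappa=\frac{a^b\lambda^{1-2g}}{32\pi^2}\sum_v\operatorname*{Res}_{\zeta=0}\frac{\sinh b\zeta}{\sinh\theta\zeta\,\sinh\zeta}\,\mathcal R^v_{g,0}.$$
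Since $h\,t\,a^b=\max(h,q)\,\lambda$, this gives (6.1).

To control the errors, first take $R=t^L$ with $L$ large. The errors $O(t^CR^{-1/2})$ and $O(t^Ca/R)$ are then smaller than any prescribed power of $1/\lambda$. Next apply Theorem 5.1 at $z=iR$, where $|\tau|=O(\log\lambda)$, to an order high enough to absorb the factor $R^{1+b}$. The value of $f_1$ is computed in appendix C. ∎

**Remark.** For $(h,q)=(2,3)$ and $(3,2)$ we obtain $f_1=-\frac1{48}$, the Painlevé I value. For $(3,4)$ and $(4,3)$ we obtain the Ising value $-\frac1{24}$.

## A Proof of the rigidity estimate

The idea is that a random configuration is close to a weighted Fekete configuration. The maximum principle and Lagrange interpolation can then be used as in weighted potential theory [30].

Let $p=6M+4$ and $d(z)=\operatorname{dist}(z,[0,\infty))$. Define
$$P_v(z)=\prod_i(z-x_{v,i}),\qquad g_v(z)=\int\log|z-y|\,\mu_v(y)\,dy,\qquad u_v=\log|P_v|-g_v+c_v,$$
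$$I_v(x)=2u_v(x)-\sum_{v'}A_{vv'}u_{v'}(-x)-\Phi_v(x),\qquad\Phi_v=\Phi_v[\mu].$$
Each node has at most three neighbours, so $I_v\le6M\ell+O(1)$ for each configuration. The constants $c_v$ shift $I$ by $\mathsf Cc$. We may therefore choose them, depending on the configuration, so that
$$\int_0^\infty e^{I_v(x)}\langle x\rangle^{-p}dx=1\quad\text{for all }v.\tag{A.1}$$

Fix a vector $m$ of positive integers with all $(\mathsf Cm)_v$ large in terms of $M$. A multiple of $\mathsf C^{-1}(1,\dots,1)$ will do. Put $m_0=2\max m_v$. Below, constants $K$ do not depend on $m$, while constants $C$ may.

For an integer $j\le m_0$, let $g_v^j$ be the logarithmic potential of the leftmost part of $\mu_v$ of mass $j$. By (R1) and (R3),
$$j\,\ell(z)-C\log T\le g_v^j(z)\le j\,\ell(z).\tag{A.2}$$
Let $\varepsilon_x=\langle x\rangle^{-M-1}$. On the disc $|z-x|\le\varepsilon_x$, both $g_v$ and $g_v^j$ differ from harmonic functions by at most $K$. This follows from (R1), on removing the part of $\mu_v$ within $2\varepsilon_x$ of $x$.

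### A.1 Upper bound

Let $B_+$ be the least number such that $u_v-g_v^{m_v}\le m_vB_+$ on $\mathbb C$ for all $v$. The function $u_v-g_v^{m_v}$ is subharmonic off $\Sigma_v$ and tends to $-\infty$ at infinity. So equality holds for some $v$ at some $x^*\in\Sigma_v$.

On the disc of radius $\varepsilon_{x^*}$ about $x^*$, the function $\exp(u_v-g_v^{m_v})$ is comparable to the modulus of a holomorphic function. By Cauchy's estimate, $u_v-g_v^{m_v}\ge m_vB_+-K$ on a subinterval of $\Sigma_v$ of length $\varepsilon_{x^*}/K$. On this subinterval, (A.2) and (R2) give
$$I_v\ge(\mathsf Cm)_v\,\big(B_++\ell(x^*)\big)-M\ell(x^*)-C\log T .$$
We may assume $(\mathsf Cm)_v\ge2M+1+p$. Then (A.1) forces $B_+\le C\log T$. Hence, for every configuration,
$$u_v(z)\le C\ell(z),\qquad u_{v,i}:=\log|P_v'(x_{v,i})|-g_v(x_{v,i})+c_v\le C\ell(x_{v,i}).\tag{A.3}$$
The second bound follows from the first by Cauchy's estimate.

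### A.2 Resampling one eigenvalue

Let $\beta_{v,i}=\lim_{x\to x_{v,i}}e^{I_v(x)}/(x-x_{v,i})^2$. Equivalently,
$$\log\beta_{v,i}=2u_{v,i}-\sum_{v'}A_{vv'}u_{v'}(-x_{v,i})-\Phi_v(x_{v,i}).\tag{A.4}$$
Label the eigenvalues at random, and let $f$ be the conditional density of $x_{v,i}$ given all the others. Then
$$\frac{e^{I_v(x)}}{\beta_{v,i}}=(x-x_{v,i})^2\,\frac{f(x)}{f(x_{v,i})}.$$
Integrate this against $\langle x\rangle^{-p}$ and use (A.1). The conditional mean of $\langle x_{v,i}\rangle^{-p}/\beta_{v,i}$ is then
$$\iint(x-y)^2f(x)\langle x\rangle^{-p}\langle y\rangle^{-p}dx\,dy\le C\int f(x)\langle x\rangle^{2-p}dx .$$
Define
$$e^\Theta=1+\sum_{v,i}\langle x_{v,i}\rangle^{-p}\big(1+\beta_{v,i}^{-1}\big).$$
We have shown that
$$\mathbb Ee^\Theta\le1+C\,\mathbb E\sum_{v,i}\langle x_{v,i}\rangle^{2-p}<\infty .\tag{A.5}$$

### A.3 Lower bound

Put $\psi(z)=2\ell(z)-\log|z|$, so that $\psi\ge\ell+\log^+(1/|z|)$. Let $\gamma_i$ be the quantiles defined by $\int_0^{\gamma_i}\mu_v=i$. For a positive integer $j\le m_v$ consider the polynomial
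$$\Pi(z)=\text{const}\cdot z^j\prod_{2j<i\le\int\mu_v}(z-\gamma_i).$$
Let $\mu_v'$ be $\mu_v$ with its first $2j$ units of mass removed. For a suitable constant,
$$\log|\Pi(z)|-j\log|z|-g_v(z)+g_v^{2j}(z)=\int\log\frac{|z-y|}{1+y}\,\Big(\sum_{i>2j}\delta_{\gamma_i}-\mu'_v\Big)(dy).$$
The measure on the right has distribution function bounded by $1$. The integrand vanishes at infinity, and its total variation is at most $K(\ell(z)+\log^+(1/d(z)))$.

For an upper bound at $z=x>0$, replace $|x-y|$ by $\max(|x-y|,\varepsilon_x)$. By (R1) this costs $O(1)$. Using (A.2), we obtain, for an integer $K$,
$$\begin{aligned}\log|\Pi(x)|&\le g_v(x)-j\psi(x)+K\ell(x)+C\log T,\qquad x>0,\\ \log|\Pi(z)|&\ge g_v(z)-j\psi(z)-K\big(\ell(z)+\log^+\tfrac1{d(z)}\big)-C\log T .\end{aligned}\tag{A.6}$$
Choose $j=m_v-K-1$. Then $\deg\Pi<N_v$, so
$$\frac{\Pi(z)}{P_v(z)}=\sum_i\frac{\Pi(x_{v,i})}{P_v'(x_{v,i})\,(z-x_{v,i})}.\tag{A.7}$$

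Let $B_-\ge0$ be the least number such that $u_v(-x)\ge-m_v(\psi(x)+B_-)$ for all $v$ and all $x>0$. It is finite. By (A.4), (A.6) and (R2),
$$\log\Big|\frac{\Pi(x_{v,i})}{P_v'(x_{v,i})}\Big|-c_v\le-\tfrac12\log\beta_{v,i}+\tfrac12(Am)_vB_--\Big(\tfrac12(\mathsf Cm)_v-2K-1-\tfrac M2\Big)\psi(x_{v,i})+C\log T .$$
We may assume that the bracket multiplying $\psi$ is at least $p$. Since $\sum_i\beta_{v,i}^{-1/2}\langle x_{v,i}\rangle^{-p}\le e^\Theta$, equations (A.6) and (A.7) give
$$-u_v(z)\le j\psi(z)+(K+1)\big(\ell(z)+\log^+\tfrac1{d(z)}\big)+\tfrac12(Am)_vB_-+\Theta+C\log T .\tag{A.8}$$

At $z=-x$ the first two terms on the right add up to at most $m_v\psi(x)$. If $B_->0$, its minimality therefore implies $\frac12(\mathsf Cm)_vB_-\le\Theta+C\log T$ for some $v$. Substituting this in (A.8) and recalling (A.3), we get
$$|u_v(z)|\le C\big(\Theta+\ell(z)+\log^+\tfrac1{d(z)}\big).\tag{A.9}$$
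Estimate (3.2) follows from (A.3), (A.4), (A.9) and the bound $-\log\beta_{v,i}\le\Theta+p\,\ell(x_{v,i})$.

### A.4 The counting function

We have $\Delta u_v=2\pi(\mathfrak m_v-\mu_v)$. Let $f$ be a smooth bump function on a scale between $\varepsilon_x/K$ and $K\langle x\rangle$, supported within $K\langle x\rangle$ of the origin. Extend it to a bump function on the same scale in the plane. Green's formula and (A.9) give
$$\Big|\int f\,d(\mathfrak m_v-\mu_v)\Big|\le C(\Theta+\ell(x)).$$

On $[0,\infty)$, the indicator of $[0,x]$ lies between two sums of $O(\ell(x))$ such bumps, each sum agreeing with it outside $[x-\varepsilon_x,x+\varepsilon_x]$. That interval has bounded $\mu_v$-mass. This proves (3.1).

By (3.1) and (R1), $\sum_{v,i}\langle x_{v,i}\rangle^{2-p}\le C(1+\Theta)$. So (A.5) and Jensen's inequality give
$$\mathbb Ee^\Theta\le C(1+\log\mathbb Ee^\Theta).$$
The left side is finite, hence bounded by a constant. This completes the proof of Proposition 3.2. ∎

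## B Differentials on the spectral curve

### B.1 The reproducing formula

The matrix $\mathsf E$ is even and is $O(e^{-b|\operatorname{Re}\tau|})$ at infinity. Its only poles are simple poles at $i\pi m$, with residues $\mathsf A_m$. In particular it is regular at $0$. Directly from (4.8),
$$\mathsf E(\tau+i\pi)+\mathsf E(\tau-i\pi)=A\,\mathsf E(\tau),\tag{B.1}$$
$$\widehat{\mathsf E}(\zeta)=\mathsf E(\zeta+i\pi)-\mathsf E(\zeta-i\pi)=\frac{2\cosh((1-\mathsf B)\zeta)}{\sinh\zeta}.\tag{B.2}$$

By analyticity, it suffices to prove (4.9) for $\operatorname{Im}\tau>0$. In the term containing $2w(i\pi+\zeta)$, put $s=i\pi+\zeta$ and lower the contour to $\mathbb R$. Only the pole $s=\tau$ is crossed, and there $2k(\tau,s-i\pi)\sim(\tau-s)^{-1}$. This term therefore equals
$$2\pi i\,w(\tau)+2\int_{\mathbb R}k(\tau,s-i\pi)\,w(s)\,ds .$$
Symmetrize under $s\to-s$ and use (B.1). The second summand becomes $\int_{\mathbb R}k(\tau,s)Aw(s)\,ds$. It cancels the term containing $-Aw(\zeta)$, whose contour moves to $\mathbb R$ without crossing a pole. This proves (4.9).

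### B.2 The two-point function

From $\mathsf A_{m+1}+\mathsf A_{m-1}=A\mathsf A_m$ one checks that
$$\mathsf X_{m+1}-\mathsf X_{m-1}=-\mathsf A_m,\qquad\mathsf X_{m+1}+\mathsf X_{m-1}-A\mathsf X_m=-\mathbf 1_{m\text{ odd}} .$$
The function $D$ is the series (5.1) with $\mathsf X_m$ replaced by $\mathbf 1_{m\text{ odd}}$. So the second relation gives
$$w_{0,2}(\zeta+i\pi,\tau')+w_{0,2}(\zeta-i\pi,\tau')-Aw_{0,2}(\zeta,\tau')=-D(\zeta,\tau').$$
Now use the first relation and $\mathsf E'(\tau)=-\sum_m\mathsf A_m(\tau-i\pi m)^{-2}$. We get
$$w^*_{0,2}=w_{0,2}(\zeta+i\pi,\tau')-w_{0,2}(\zeta-i\pi,\tau')=-\mathsf E'(\tau'-\zeta)-\mathsf E'(\tau'+\zeta),$$
which is (5.2).

Apply the hat in the second slot as well, and use $A_{vv}=0$:
$$w_{0,2}(\hat\zeta_v;\hat\zeta'_v)=-\widehat{\mathsf E}'_{vv}(\zeta'-\zeta)-\widehat{\mathsf E}'_{vv}(\zeta'+\zeta)-\frac1{2\sinh^2\frac{\zeta-\zeta'}2}+\frac1{2\sinh^2\frac{\zeta+\zeta'}2}.$$
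Let $e_v=\frac12((1-\mathsf B)^2)_{vv}-\frac16$, so that $\widehat{\mathsf E}_{vv}=2/\zeta+2e_v\zeta+O(\zeta^3)$. At coinciding points,
$$w_{0,2}(\hat\zeta_v;\hat\zeta_v)=\frac16-2e_v-\widehat{\mathsf E}'_{vv}(2\zeta)+\frac1{2\sinh^2\zeta}=\frac1{\zeta^2}-4e_v+O(\zeta^2).\tag{B.3}$$

### B.3 Type A and the Chebyshev curve

Number the nodes of $A_{h-1}$ along the chain and put $u=\cosh(\tau/h)$. By (4.3), $G_1\,dz=\lambda\,y\,dx$ on the curve
$$x=-2T_h(u),\qquad y=\frac{2\pi S_1}{\sin\pi\theta}\,T_q(u).\tag{B.4}$$
Its finite branch points are $\tau=i\pi v$ for $1\le v\le h-1$. The local involutions are $i\pi v+\zeta\mapsto i\pi v-\zeta$.

We claim that, for $2g-2+n>0$, the forms $w_{g,n}(1,\tau_1;\dots;1,\tau_n)\prod d\tau_j$ are the differentials of [21] for (B.4). The normalization is $B=du\,du'/(u-u')^2$, with recursion kernel $\frac12\int_{\bar p}^pB\big/\big((y(p)-y(\bar p))\,dx\big)$.

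With congruences taken modulo $2h$, we have
$$(\mathsf A_m)_{1v}=\mathbf 1_{m\equiv v}-\mathbf 1_{m\equiv-v},\qquad(\mathsf X_m)_{11}+\mathbf 1_{m\text{ even}}=\mathbf 1_{m\equiv0}.$$
Therefore
$$w_{0,2}(1,\tau;1,\tau')\,d\tau\,d\tau'=B-\frac{dx\,dx'}{(x-x')^2},\qquad 2k_{1v}(\tau,\zeta)\,d\tau=\int_{i\pi v-\zeta}^{i\pi v+\zeta}B(\tau,\cdot).$$

An odd vector function $w$ satisfying (B.1) is determined by its first component, and
$$\widehat w_v(\zeta)=w_1(i\pi v+\zeta)+w_1(i\pi v-\zeta).$$
So the hat at the node $v$ is the antisymmetrization of $w_1d\tau$ at the $v$-th branch point. This applies to $G\,dz/d\tau$, so $k_{1v}/y_v$ is the recursion kernel. It also applies to each slot of $w_{g,n}$ when $2g-2+n>0$.

In the recursion of [21] the symmetrized forms vanish at the branch points, by the linear loop equations. The quadratic expression in that recursion may thus be replaced by $-\frac14$ times its antisymmetrization in both slots.

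The term $B(p,\bar p)$ needs a separate check. If $B=((\zeta-\zeta')^{-2}+B_0+\cdots)\,d\zeta\,d\zeta'$ at the branch point, then antisymmetrizing twice and comparing with appendix B.2 gives $B_0=-e_v$. So $B(p,\bar p)$ agrees with $-\frac14$ times (B.3) up to $O(\zeta^2)$. The two recursions therefore coincide, and the claim follows by induction.

## C Derivation of $f_1$

The function $\mathcal R^v_{1,0}$ is (B.3). Since $(\theta-1)^2=b^2$,
$$\frac{\sinh b\zeta}{\sinh\theta\zeta\,\sinh\zeta}=\frac1{q\,\zeta}\Big(1-\frac\theta3\zeta^2+O(\zeta^4)\Big).$$
The sum of the residues in (6.1) is thus $-\frac1q\big(\frac{r\theta}3+4\sum_ve_v\big)$.

The exponents $m_j$ are symmetric under $m\mapsto h-m$. They also satisfy $\sum_jm_j(h-m_j)=rh(h+1)/6$, as one checks from the ADE tables. Hence $\operatorname{tr}(1-\mathsf B)^2=r(2-b)/6$ and $\sum_ve_v=-rb/12$. Therefore
$$f_1=-\frac{\max(h,q)}{16}\cdot\frac{r(q-1)}{3hq}=-\frac{r(q-1)}{48\min(h,q)}=-\frac{r(q-1)}{24(h+q-1)} .$$
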